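\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage{times}
\usepackage{geometry}
\def \RR {\mathbb R}
\def \ZZ {\mathbb Z}
\def \eps {\varepsilon}
\def \vphi {\varphi}
\def \cT {\mathcal T}
\def \cZ {\mathcal Z}
\def \MM {\mathbf M}
\def \Sq {\mathrm{Sq}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Convex localization and the volume spectrum of a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to a factor depending only on $n$, the minimax volume of every mod $2$ cohomology class of the space of $k$-cycles in the unit $n$-ball. For iterated Steenrod squares of the fundamental class, this removes the $\eps$ from Guth's lower bound. A general class is a sum of products of distinct iterated squares. Its minimax volume is found by adding over the factors of each product and taking the smallest of the results. The lower bound comes from multi-dimensional convex localization, carried out inside a shrinking Gaussian window.
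\end{abstract}

\section{Introduction}

A family of $k$-dimensional cycles that sweeps out the unit ball $B^n \subseteq \RR^n$ must contain a cycle of large volume. This waist inequality is the first in a hierarchy of minimax problems introduced by Gromov \cite{Gr88, Gr03}. Fix $1 \leq k < n$ and set $\ell = n-k$. Let $\cZ$ be the space of mod $2$ flat $k$-cycles in $B^n$ relative to the boundary, and write $\MM(z)$ for the mass of $z \in \cZ$ in the open ball. Homology and cohomology are always taken with coefficients in $\ZZ_2$. The {\it minimax volume} of a non-zero class $\alpha \in H^q(\cZ)$, $q \geq 1$, is
$$ V(\alpha) = \inf_{F^* \alpha \neq 0} \ \sup_{x \in X} \MM(F(x)), $$
where $F: X \rightarrow \cZ$ runs over continuous maps from compact polyhedra. These numbers form the volume spectrum of the ball.

\medskip By Almgren's theorem \cite{Alm}, $\cZ$ is an Eilenberg--MacLane space $K(\ZZ_2, \ell)$ up to weak equivalence. Let $a \in H^{\ell}(\cZ)$ be the fundamental class. For a class $\beta$ of degree $q$ write $\Sq_i \beta = \Sq^{q-i} \beta$, so that $\Sq_0 \beta = \beta^2$. A {\it tower} is a class of the form
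\begin{equation} y = \Sq_0^{Q_0} \, \Sq_1^{Q_1} \cdots \Sq_{\ell-1}^{Q_{\ell-1}} a \qquad \qquad (Q_0, \ldots, Q_{\ell-1} \geq 0), \label{tower} \end{equation}
where the exponents denote iteration. Its {\it weight} is
$$ v(y) = \prod_{i=0}^{\ell-1} 2^{\, Q_i (\ell-i)/(n-i)}. $$
Guth \cite{Guth} proved that $V(a^p)$ has the order of magnitude of $p^{\ell/n}$, and that for every tower and every $\eps > 0$,
\begin{equation} c(n, \eps) \prod_{i=0}^{\ell-1} (2 - \eps)^{\, Q_i (\ell-i)/(n-i)} \leq V(y) \leq C(n) \cdot v(y). \label{guth} \end{equation}
This leaves two problems: to decide whether $\eps$ is needed, and to estimate $V(\alpha)$ for the remaining classes. See \cite{Gr20} for the wider context. The later work known to us concerns cup powers. It includes the Weyl laws in \cite{LMN, GL, Staffa, Weyl} and the estimates for the cube in \cite{AHK}. Here we solve both problems. Throughout, $c, C, c', \ldots$ are positive constants that depend only on $n$ and may change from line to line.

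\begin{theorem} Every tower $y$ satisfies $c \cdot v(y) \leq V(y) \leq C \cdot v(y)$. \label{thm_tower}
\end{theorem}

Serre \cite{Serre} showed that $H^*(\cZ)$ is the polynomial algebra on the towers with $Q_0 = 0$. Equivalently, the products $y_S = \prod_{y \in S} y$, where $S$ runs over all finite sets of towers, form a linear basis. Put $w(S) = \sum_{y \in S} v(y)$. Our main result contains Theorem \ref{thm_tower}.

\begin{theorem} Let $\alpha = y_{S_1} + \ldots + y_{S_m}$ be a non-zero class of positive degree, expanded in this basis. Then
$$ c \cdot \min_j w(S_j) \leq V(\alpha) \leq C \cdot \min_j w(S_j). $$
\label{thm_main}
\end{theorem}

The additivity in Theorem \ref{thm_main} goes beyond the usual Lusternik--Schnirelmann argument. Consider a product of $J$ towers whose weights are comparable to $W$. Confining each factor to its own small ball gives a lower bound of order $J^{\ell/n} W$. This is the correct order when the factors are all equal. When they are distinct, the answer is $J W$. For $\ell \geq 2$ the number of distinct towers of weight comparable to $W$ tends to infinity with $W$, so the two bounds really differ. The theorem also tells how much homology is present below a given mass.

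\begin{corollary} Let $b(W)$ be the rank of the map $H_*(\{ \MM \leq W \}) \rightarrow H_*(\cZ)$. Then, as $W \rightarrow \infty$,
$$ \log_2 b(W) = (1 + o(1)) \binom{n}{k} \frac{(\log_2 W)^{\ell}}{\ell!}. $$
\label{cor_rank}
\end{corollary}

Our lower bound adapts Klartag's treatment \cite{K} of Gromov's pancake method \cite{Gr03}. There, space is bisected repeatedly, with each cut taken from an $\ell$-dimensional sphere of halfspaces that is fixed in advance. The resulting convex cells are nearly $\ell$-dimensional, and each has a center near which much of its measure lies. From the topological point of view, this rests on the identity $\Sq_{\ell} a = a$. For $\Sq_i$ one has only an $i$-dimensional sphere of cuts, and the cells become nearly $i$-dimensional. We show that their thickness decays at the optimal rate, with a bounded total loss. We also multiply the cells by Gaussian factors, somewhat as in Eldan's localization \cite{Eldan}, in order to keep their centers clustered. The peak estimate from \cite{K} shows that this costs a bounded factor. The clustering allows us to add up the contributions of different towers.

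\medskip Section \ref{sec_top} contains the topological input, which is essentially due to Guth. The localization is carried out in Section \ref{sec_loc}, and the lower bound is deduced in Section \ref{sec_lower}. In Section \ref{sec_upper} we prove the upper bound by combining Guth's bending of parallel planes with a computation of the basis dual to $\{ y_S \}$.

\medskip We write $A \approx B$ when $c A \leq B \leq C A$. Balls are closed and have positive radius.

\section{Steenrod squares and antipodal trees}
\label{sec_top}

The topology of the abelian group $\cZ$ is given by the norm $\| z \|$, the infimal mass of a $(k+1)$-chain whose relative boundary is $z$. We use the following standard facts \cite{Alm, Guth, LMN}.
\begin{enumerate}
\item[(F1)] The family of all $k$-planes parallel to a given one generates $\pi_{\ell}(\cZ) = \ZZ_2$.
\item[(F2)] $\| z \| \leq C \MM(z)$ for all $z \in \cZ$.
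\item[(F3)] The class $a$ vanishes on $\{ z \, ; \, \| z \| < \eps_0 \}$ for some $\eps_0 = \eps_0(n) > 0$.
\end{enumerate}
Recall the reason for (F3). One evaluates $a$ on a finely triangulated $\ell$-cycle by gluing small fillings into a relative $n$-cycle. If all members of the family have small norm, then they can be coned off, one skeleton at a time, by isoperimetric fillings. The obstruction on each top simplex is a relative $n$-cycle of small mass, and hence it is zero.

\begin{lemma}[Guth \cite{Guth}] Let $Y$ be a compact polyhedron, let $\beta \in H^q(Y)$ and let $A \subseteq S^i \times Y$ be closed. Assume that the pullback of $\beta$ vanishes on the complement of $A$. Then $\Sq_i \beta$ vanishes on the complement of the closed set
$$ A' = \{ x \in Y \, ; \, \exists \theta \in S^i, \ (\theta, x) \in A \text{ and } (-\theta, x) \in A \}. $$
\label{lem_sq}
\end{lemma}

\begin{proof} Set $Y' = Y \setminus A'$, $E = S^i \times Y'$ and $U = E \setminus A$. The pullback of $\beta$ to $E$ comes from $H^q(E, U)$. Hence its total square, which is a class on $S^{\infty} \times_{\ZZ_2} (E \times E)$, vanishes on
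$$ S^{\infty} \times_{\ZZ_2} \left( (U \times E) \cup (E \times U) \right). $$
The map $(\pm \theta, x) \mapsto [\theta, (\theta, x), (-\theta, x)]$ sends $\RR P^i \times Y'$ into this subspace. By naturality and the construction of the Steenrod squares \cite[Section 4.L]{Hat}, it pulls the total square back to $\sum_{j \leq i} \omega^j \times \Sq_j \beta$, where $\omega$ generates the cohomology of $\RR P^i$. Every coefficient in this sum therefore vanishes on $Y'$.
\end{proof}

Let $\Theta = S^{i_1} \times \ldots \times S^{i_T}$. A non-empty set $\cT \subseteq \Theta$ is a {\it tree} if the following holds for all $\theta \in \cT$ and $t \leq T$: among the elements of $\cT$ that share their first $t-1$ coordinates with $\theta$, the $t$-th coordinate takes exactly the two values $\pm \theta_t$. A tree has $2^T$ elements. With the tower (\ref{tower}) we associate the space
$$ \Theta(y) = (S^0)^{Q_0} \times (S^1)^{Q_1} \times \ldots \times (S^{\ell-1})^{Q_{\ell-1}}. $$

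\begin{proposition} Let $F: X \rightarrow \cZ$ satisfy $F^* y_S \neq 0$. For each $y \in S$, let $B_y(\theta) \subseteq B^n$ be a ball that depends continuously on $\theta \in \Theta(y)$. Then there exist $x \in X$ and trees $\cT_y \subseteq \Theta(y)$ with the following property: for all $y \in S$ and $\theta \in \cT_y$, the mass of $F(x)$ in the interior of $B_y(\theta)$ is at least $c r^k$, where $r$ is the radius of this ball. \label{prop_top}
\end{proposition}

\begin{proof} Given a ball $B \subseteq B^n$, dilate it onto $B^n$ and project its exterior radially onto $\partial B^n$. This Lipschitz map induces a map $R_B: \cZ \rightarrow \cZ$, and $R_B z$ is jointly continuous in $B$ and $z$. Enlarging $B$ linearly to $B^n$ gives a homotopy from $R_B$ to the identity. Thus, by (F3), the pullback of $F^* a$ to $\Theta(y) \times X$ vanishes outside the closed set
$$ A_y = \{ (\theta, x) \, ; \, \| R_{B_y(\theta)} F(x) \| \geq \eps_0 \}. $$
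Apply Lemma \ref{lem_sq} to the factors of $\Theta(y)$, from the last to the first. We find that $F^* y$ vanishes outside the closed set $X_y$ of all points $x$ with $\cT \times \{ x \} \subseteq A_y$ for some tree $\cT$. Since the product of the classes $F^* y$ is non-zero, the sets $X_y$ have a common point. The mass bound follows from (F2) by scaling.
\end{proof}

\section{Pancakes in a shrinking Gaussian window}
\label{sec_loc}
\setcounter{equation}{0}

In this section we fix $0 \leq i \leq n-2$ and set $\kappa = 2^{-1/(n-i)}$. Our aim is the following packing result.

\begin{proposition} For every $Q \geq 0$ there are balls $B(\theta) \subseteq B^n$ of radius at most $\kappa^Q$, depending continuously on $\theta \in (S^i)^Q$, with the following properties.
\begin{enumerate}
\item[(i)] For any tree $\cT$, the balls $B(\theta)$ with $\theta \in \cT$ are disjoint, and at least half of them have radius at least $c \kappa^Q$.
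\item[(ii)] If $\theta$ and $\theta'$ share their first $t$ coordinates, then the diameter of $B(\theta) \cup B(\theta')$ is at most $C \kappa^t (1 + \min \{ t, Q-t \})^2$.
\end{enumerate} \label{prop_pack}
\end{proposition}

A {\it $\lambda$-cell} is a function of the form
$$ f(x) = A \cdot 1_P(x) \, e^{-|x - p|^2 / (2 \lambda^2)}, $$
where $P \subseteq B^n$ is a convex body, $A > 0$ and $p \in \RR^n$. Let $\sigma_1 \geq \ldots \geq \sigma_n$ be the square roots of the eigenvalues of the covariance matrix of $f / \int f$. The Brascamp--Lieb inequality \cite{BL} gives $\sigma_1 \leq \lambda$.

\medskip When working with a given cell, we use orthonormal coordinates that are centered at its barycenter and diagonalize its covariance. Since $f$ is log-concave, the standard pointwise bounds for isotropic densities (see \cite[Section 5]{LV}) give
\begin{equation} c \| f \|_{\infty} \prod_j 1_{\{ |x_j| \leq c \sigma_j \}} \leq f(x) \leq C \| f \|_{\infty} \prod_j e^{-c |x_j| / \sigma_j}. \label{ptwise} \end{equation}
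For $r > 0$ write $f^{[r]}(x) = \sup_{|x' - x| \leq r} f(x')$. It follows from (\ref{ptwise}) that $f^{[r]}$ satisfies the same bounds with $\sigma_j + r$ in place of $\sigma_j$. The two quantities that we shall follow are
\begin{equation} \Phi_r(f) = \prod_{j=1}^n \left(1 + \frac{r}{\sigma_j} \right) \approx \frac{\int f^{[r]}}{\int f}, \qquad \quad
D(f) = \frac{\lambda^i \| f \|_{\infty}}{\int f} \approx \frac{\lambda^i}{\sigma_1 \cdots \sigma_n}. \label{pot} \end{equation}
The first will contract along the construction, so that constant factors do it no harm. The second must be controlled with no such factors.

\medskip We first choose the spheres of cuts. Let $\gamma(s) = (1, s, \ldots, s^{n-1})$, and for $s = 1, 2, \ldots$ let $E_s$ be the span of $\gamma(s), \gamma'(s), \ldots, \gamma^{(i)}(s)$. Identify $S^i$ with the unit sphere of $E_s$ by a linear isometry. Given a cell $f$ and $\theta \in (S^i)^m$, define the cell $f_{\theta}$ by $m$ successive {\it cuts}. In the $s$-th cut we restrict the current function to the halfspace that has inner normal $\theta_s \in E_s$ and carries half of its integral. Below, $C_m$ denotes constants that depend on $n$ and $m$.

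\begin{lemma} Let $f$ be a $\lambda$-cell and let $0 < r \leq \lambda$. Then for any tree $\cT \subseteq (S^i)^m$,
$$ 2^{-m} \sum_{\theta \in \cT} \Phi_r(f_{\theta}) \leq C \Phi_r(f) + C_m r^{n-i} D(f), $$
where $C$ does not depend on $m$. \label{lem_cut}
\end{lemma}

\begin{proof} Let $E \subseteq \RR^n$ be any subspace of dimension $i+1$. The orthogonal projection from $E_s$ to $E$ is singular only if $s$ is a root of a Wronskian of $i+1$ linearly independent polynomials of degree less than $n$. There are at most $n^2$ such roots. By compactness of the Grassmannian, there exists $\eta = \eta(n,m) > 0$ with the following property: for every $E$ and for all but $n^2$ of the indices $s \leq m$, each unit vector of $E_s$ has a projection of length at least $\eta$ to $E$. Call these indices {\it transversal}, taking for $E$ the span of the first $i+1$ coordinate axes of $f$.

\medskip Let $H$ be a hyperplane whose unit normal $\nu$ belongs to $E_s$, with $s$ transversal. Then $\sigma_j |\nu_j| \geq c \eta \sigma_{i+1}$ for some $j$. Integrating the upper bound for $f^{[r]}$, first in the $j$-th variable, we get
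\begin{equation} \int_{H + r B^n} f^{[r]} \leq \frac{C r}{\eta \sigma_{i+1}} \int f^{[r]}. \label{slab} \end{equation}
The tree $\cT$ uses fewer than $2^m$ hyperplanes. If $x$ is at distance greater than $r$ from all of those with a transversal index, then the ball $x + r B^n$ meets the supports of at most $2^{n^2}$ of the cells $f_{\theta}$. Also, $f_{\theta}^{[r]} \leq f^{[r]}$ everywhere. Hence, by (\ref{slab}),
$$ \sum_{\theta \in \cT} \int f_{\theta}^{[r]} \leq \min \left \{ 2^{n^2} + \frac{C 4^m r}{\eta \sigma_{i+1}}, \ 2^m \right \} \int f^{[r]}. $$
Recall that $\int f_{\theta} = 2^{-m} \int f$. If $4^m r \leq \eta \sigma_{i+1}$, then (\ref{pot}) bounds the average in the lemma by $C \Phi_r(f)$. Otherwise, the average is at most $C 2^m \Phi_r(f)$. In this case $\sigma_j + r \leq C_m r$ for $j > i$, while $\sigma_j + r \leq 2 \lambda$ for all $j$. Therefore $\Phi_r(f) \leq C_m r^{n-i} D(f)$.
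\end{proof}

The second operation is {\it shrinking}. Given a $\lambda$-cell $f$ and $\lambda' \leq \lambda / 2$, put $\delta = (\lambda')^{-2} - \lambda^{-2}$ and
$$ \tilde{f}(x) = f(x) \, e^{-\delta |x - p|^2 / 2}, $$
where $p$ is chosen to maximize $\int \tilde{f}$. Then $\tilde{f}$ is a $\lambda'$-cell. The maximizer is unique, because the Hessian of $\log \int \tilde{f}$ with respect to $p$ is at most $(-\delta + \delta^2 (\lambda')^2) \, Id < 0$.

\medskip We use the following peak estimate of Klartag \cite[Lemma 5.1]{K}. If a probability measure $\nu$ on $\RR^j$ has a log-concave density with respect to the standard Gaussian measure $\gamma_j$, then there is a point $x_0$ with $\nu(x_0 + \rho B^j) \geq \gamma_j(\rho B^j)$ for all $\rho \geq 0$.

\begin{lemma} Assume that $\mu = \lambda' / \lambda \in [\mu_0, 1/2]$ and $0 < r \leq \lambda'$. Then $\int \tilde{f} \geq c \mu^n \int f$, and
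$$ \Phi_r(\tilde{f}) \leq C \Phi_r(f), \qquad \quad r^{n-i} D(\tilde{f}) \leq r^{n-i} D(f) + C_0 \frac{r}{\lambda} \Phi_r(f). $$
Here $C_0$ depends on $n$ and $\mu_0$, while $c$ and $C$ depend only on $n$. \label{lem_shrink}
\end{lemma}

\begin{proof} Note that $\delta \approx (\lambda')^{-2}$. Comparing $p$ with the barycenter of $f$ and using (\ref{ptwise}),
$$ \int \tilde{f} \geq c \| f \|_{\infty} \prod_j \min \{ \sigma_j, \lambda' \}. $$
This proves the first claim, as $\sigma_j \leq \lambda$. Since $r \leq \lambda'$, we have $\tilde{f}^{[r]}(x) \leq C f^{[r]}(x) e^{-c |x-p|^2 / (\lambda')^2}$. Integrating one variable at a time,
$$ \int \tilde{f}^{[r]} \leq C \| f \|_{\infty} \prod_j \min \{ \sigma_j + r, \lambda' \}. $$
The ratio of the last two bounds gives $\Phi_r(\tilde{f}) \leq C \Phi_r(f)$.

\medskip Set $R = \int \tilde{f} / \int f$, so that $D(\tilde{f}) \leq D(f) \mu^i / R$. Let $\xi$ be a random vector with density $f / \int f$, and let $\xi'$ consist of its first $j$ coordinates, where $0 \leq j < n$. By the Pr\'ekopa--Leindler inequality, the peak estimate applies to $\xi' / \lambda$. It provides $p' \in \RR^j$ with
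$$ \mathbb{E} \, e^{-\delta |\xi' - p'|^2 / 2} \geq (1 + \delta \lambda^2)^{-j/2} = \mu^j. $$
Compare $p$ with $(p', 0)$, and use the inequality $e^{-s-t} \geq e^{-s} - t$ for $s, t \geq 0$. We obtain
\begin{equation} R \geq \mu^j - n (\sigma_{j+1} / \lambda')^2. \label{peak} \end{equation}

Suppose first that $i \geq 1$ and $\sigma_i \leq c_0 \lambda$, for a sufficiently small $c_0 = c_0(n, \mu_0)$. Then (\ref{peak}) with $j = i-1$ yields $R \geq \mu^{i-1} / 2 \geq \mu^i$, and so $D(\tilde{f}) \leq D(f)$.

In the remaining case, $\sigma_1, \ldots, \sigma_i$ all exceed $c_0 \lambda$. By (\ref{peak}) with $j = i$ and the bound $R \geq c \mu_0^n$, we have $\mu^i / R \leq 1 + C_0 \sigma_{i+1} / \lambda$. Moreover, with a new value of $C_0$,
$$ D(f) \, \sigma_{i+1} \leq \frac{C_0}{\sigma_{i+2} \cdots \sigma_n} \leq \frac{C_0 \Phi_r(f)}{r^{n-i-1}}. $$
The last claim of the lemma follows.
\end{proof}

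\begin{proof}[Proof of Proposition \ref{prop_pack}] For $0 \leq t \leq Q$ put
$$ r_t = \kappa^t, \qquad \lambda_t = \kappa^t (1 + \min \{ t, Q-t \})^2. $$
Let $m$ be a large integer, to be fixed shortly, with $\kappa^m (1+m)^2 \leq 1/2$. Then $\lambda_{t+m} / \lambda_t$ lies between $\mu_0 = \kappa^m (1+m)^{-2}$ and $1/2$.

\medskip Given $\theta \in (S^i)^Q$, start from the $\lambda_0$-cell $1_{B^n} e^{-|x|^2/2}$. Suppose that we have a $\lambda_t$-cell, where $t$ is a multiple of $m$ and $t + m \leq Q$. Perform $m$ cuts with the parameters $\theta_{t+1}, \ldots, \theta_{t+m}$, and then shrink the result to a $\lambda_{t+m}$-cell. When fewer than $m$ coordinates remain, perform the corresponding cuts and stop. Let $g_{\theta}$ be the final cell.

Let $B(\theta)$ be the ball of radius $\min \{ \kappa^Q, c' \sigma_n(g_{\theta}) \}$ around the barycenter of $g_{\theta}$. By (\ref{ptwise}), it lies in the interior of the support of $g_{\theta}$ if $c'$ is small. The balls of a tree are therefore disjoint. Each bisecting hyperplane and each maximizer $p \in B^n$ is unique. Hence $g_{\theta} \in L^1(B^n)$ and $B(\theta)$ depend continuously on $\theta$.

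\medskip Fix a tree. For $t$ a multiple of $m$, let $\bar{\Phi}_t$ and $\bar{D}_t$ be the averages of $\Phi_{r_t}(f)$ and $r_t^{n-i} D(f)$ over the $2^t$ cells $f$ at stage $t$. A block of $m$ cuts multiplies $D$ by at most $2^m$, while $r_{t+m}^{n-i} = 2^{-m} r_t^{n-i}$. Expanding the product in (\ref{pot}) shows that $\Phi_{r_{t+m}} \leq 1 + \kappa^m \Phi_{r_t}$. Lemma \ref{lem_cut} with $r = r_t$, followed by Lemma \ref{lem_shrink} with $r = r_{t+m}$, now gives
\begin{align*} \bar{\Phi}_{t+m} & \leq C \kappa^m \bar{\Phi}_t + C_m (1 + \bar{D}_t), \\
\bar{D}_{t+m} & \leq \bar{D}_t + C_m \frac{r_t}{\lambda_t} (1 + \bar{\Phi}_t + \bar{D}_t), \end{align*}
with $C_m \geq 1$ and with $C$ independent of $m$. Fix $m = m(n)$ so that also $C \kappa^m \leq 1/2$. Then $W_t = \max \{ \bar{\Phi}_t, 2 C_m (1 + \bar{D}_t) \}$ satisfies
$$ W_{t+m} \leq (1 + C' r_t / \lambda_t) W_t. $$
Since $\sum_t r_t / \lambda_t \leq 4$ and $W_0 \leq C$, the numbers $W_t$ are bounded. By (\ref{pot}), the last incomplete block multiplies $\Phi_r$ by at most $C 2^m$. Thus the average of $\kappa^Q / \sigma_n(g_{\theta})$ over the tree is at most $C$, and (i) follows from Markov's inequality.

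\medskip Each cut or shrinking replaces a $\lambda$-cell $f$ by a smaller function whose integral is at least $c \int f$. By the Cauchy--Schwarz inequality, it moves the barycenter by at most $C \sigma_1 \leq C \lambda$. The numbers $\lambda_t$ decrease at least geometrically along the multiples of $m$, and they change by a bounded factor within a block. So the barycenter moves by at most $C \lambda_t$ after the $t$-th cut, and (ii) follows.
\end{proof}

\section{Keeping different towers apart}
\label{sec_lower}
\setcounter{equation}{0}

For the tower (\ref{tower}) set $h_{-1} = 0$ and
$$ h_j = \sum_{i=0}^j \frac{Q_i}{n-i} \quad (0 \leq j < \ell), \qquad \quad \tau_y(h) = k h + \sum_{j=0}^{\ell-1} \min \{ h, h_j \}. $$
The function $\tau_y$ has slope $n-j$ on $[h_{j-1}, h_j]$, so $\tau_y(h_j) = Q_0 + \ldots + Q_j$. Writing $T = \sum_j Q_j$, we have
\begin{equation} v(y) = 2^{h_0 + \ldots + h_{\ell-1}} = 2^T \cdot 2^{-k h_{\ell-1}}. \label{weight} \end{equation}

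We build the balls $B_y(\theta)$, for $\theta \in \Theta(y)$, in $\ell$ phases. In phase $j$ we apply Proposition \ref{prop_pack} with $i = j$ and $Q = Q_j$ to the next $Q_j$ coordinates of $\theta$. We place the resulting ball inside the ball of the previous phase, using the homothety that maps $B^n$ onto the latter. The ball of phase $j$ has radius at most $2^{-h_j}$, and $B_y(\theta)$ is the ball of the last phase.

\medskip Fix a tree $\cT_y \subseteq \Theta(y)$, and call the balls $B_y(\theta)$ with $\theta \in \cT_y$ the {\it balls of $y$}. Give each of them the weight $2^{-T} v(y)$. Call such a ball {\it good} if the lower bound on the radius in Proposition \ref{prop_pack}(i) holds in all of its phases. The construction has three properties.
\begin{enumerate}
\item[(P1)] The good balls have total weight at least $2^{-\ell} v(y)$. By (\ref{weight}), a good ball of radius $r$ has weight at most $C r^k$.
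\item[(P2)] The tree has $2^{\tau_y(h_j)}$ balls of phase $j$. They are disjoint, and each contains balls of $y$ of total weight $2^{-\tau_y(h_j)} v(y)$. Those that contain a good ball have radius $\approx 2^{-h_j}$.
\item[(P3)] Let $0 \leq h \leq h_{\ell-1}$, and let $d$ be the distance from $h$ to $\{ h_{-1}, \ldots, h_{\ell-1} \}$. Then the balls of $y$ are covered by at most $2^{\tau_y(h)}$ sets of diameter at most $C 2^{-h} (1+d)^2$.
\end{enumerate}
To verify (P3), suppose that $h \in [h_{j-1}, h_j]$. Group the elements of the tree by their first $\lfloor \tau_y(h) \rfloor$ coordinates, and apply Proposition \ref{prop_pack}(ii) in phase $j$ with $t = \lfloor (n-j)(h - h_{j-1}) \rfloor$.

\medskip For two towers $y$ and $y'$, with parameters $h_j$ and $h_j'$, define $d(y,y') = \sum_j |h_j - h_j'|$.

\begin{lemma} Let $y \neq y'$ be towers, each with an arbitrary tree. One can delete balls of total weight at most
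$$ C 2^{-c \, d(y,y')} (v(y) + v(y')) $$
so that no remaining good ball of $y$ meets a remaining good ball of $y'$. \label{lem_apart}
\end{lemma}

\begin{proof} Write $d = d(y,y')$ and $\Delta = \tau_y - \tau_{y'}$, a piecewise linear function on $[0, \infty)$. We have $\Delta(0) = 0$ and $\Delta(\infty) = \log_2 (v(y) / v(y'))$. Its derivative is
$$ \Delta'(h) = \sum_j \left( 1_{\{ h_j > h \}} - 1_{\{ h_j' > h \}} \right). $$
Both sequences are non-decreasing, so no two terms in this sum have opposite signs. Hence $\int |\Delta'| = d$. Since $\Delta$ has at most $2 \ell$ non-constant pieces, $M = \max |\Delta| \geq d / (4 \ell)$. Exchanging the towers if necessary, we may assume that $M = \max \Delta$.

\medskip If $\Delta(\infty) = M$, then $v(y') = 2^{-M} v(y)$, and we delete all balls of $y'$.

Otherwise, let $h > 0$ be the largest point with $\Delta(h) = M$. The slope of $\Delta$ drops at $h$, so $h = h_j$ for some $j$. The slope is negative just to the right of $h$, so $h < h_{\ell-1}'$. Moreover, $|h - h_j'| \leq d$. By (P3), the balls of $y'$ are covered by $2^{\tau_{y'}(h)}$ sets of diameter at most $C 2^{-h} (1+d)^2$. By (P2) and a comparison of volumes, each of these sets meets at most $C (1+d)^{2n}$ of the phase $j$ balls of $y$ that contain a good ball. Delete all balls of $y$ inside these phase $j$ balls. Their total weight is at most
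$$ C (1+d)^{2n} \, 2^{\tau_{y'}(h) - \tau_y(h)} v(y) \leq C (1+d)^{2n} \, 2^{-d/(4 \ell)} v(y). $$
This proves the lemma.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm_main}] Let $F^* \alpha \neq 0$. Then $F^* y_S \neq 0$ for one of the sets $S$ in the expansion of $\alpha$. Apply Proposition \ref{prop_top} to the balls just constructed. We obtain a cycle $z = F(x)$ and a tree for each $y \in S$. By (P1), the mass of $z$ in each good ball is at least $c$ times the weight of that ball.

\medskip Sort the towers of $S$ according to the residue of $(Q_0, \ldots, Q_{\ell-1})$ modulo an integer $L$. One of the classes, call it $S'$, satisfies $w(S') \geq L^{-\ell} w(S)$. The distance $d(y,y')$ is comparable to the Euclidean distance between the exponent vectors of $y$ and $y'$. Therefore, for each $y \in S'$,
$$ \sum_{y' \in S' \setminus \{ y \}} 2^{-c \, d(y,y')} \leq \sum_{q \in \ZZ^{\ell} \setminus \{ 0 \}} 2^{-c' L |q|}, $$
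and the right-hand side tends to zero as $L \rightarrow \infty$. For a large $L = L(n)$, applying Lemma \ref{lem_apart} to all pairs in $S'$ deletes a total weight of at most $2^{-\ell-1} w(S')$. The remaining good balls of the towers in $S'$ are pairwise disjoint. By (P1), their total weight is at least $2^{-\ell-1} w(S')$. Hence $\MM(z) \geq c \, w(S)$.
\end{proof}

\section{Families of parallel planes}
\label{sec_upper}
\setcounter{equation}{0}

Let $G_{\ell}$ be the group of finite subsets of $(0,1)^{\ell}$ under symmetric difference. In its topology, points cancel in pairs when they collide and disappear when they reach the boundary. This group is a $K(\ZZ_2, \ell)$, see \cite{McC}.

If $\pi: \RR^n \rightarrow \RR^{\ell}$ is a surjective affine map with $\pi(B^n) \subseteq (0,1)^{\ell}$, then
$$ z_{\pi}(\xi) = \sum_{p \in \xi} \pi^{-1}(p) \cap B^n $$
defines a continuous homomorphism $G_{\ell} \rightarrow \cZ$. By (F1), it is a weak equivalence. We use it to identify the homology and cohomology of the two groups. The identification does not depend on $\pi$, since $a$ generates the cohomology under products and Steenrod squares.

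\medskip Let $\{ y_S^* \}$ be the basis of homology dual to $\{ y_S \}$, and write $y^* = y_{\{ y \}}^*$. The class $a$ is primitive, hence so is every tower. The coproduct of $y_S$ is thus the sum of $y_{S'} \otimes y_{S \setminus S'}$ over all $S' \subseteq S$. Dually, for the Pontryagin product,
\begin{equation} y_S^* = \prod_{y \in S} y^*. \label{dual} \end{equation}

For $N = (N_1, \ldots, N_{\ell})$, let $X(N)$ be the set of all $\xi \in G_{\ell}$ whose projection to the first $j$ coordinates has at most $N_j$ points, for each $j$. Note that $X(N) + X(N') \subseteq X(N + N')$. For the tower (\ref{tower}) put
$$ N_j(y) = 2^{Q_0 + \ldots + Q_{j-1}} \qquad (1 \leq j \leq \ell), $$
and let $N(S) = \sum_{y \in S} N(y)$. The vector $N(y)$ determines $y$. An induction on the number of squares shows that $\deg y = \sum_j N_j(y)$. The cycles in the next proof are Cartan's suspensions and divided powers \cite{Cartan}.

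\begin{lemma} For every tower $y$, the class $y^*$ lies in the image of $H_*(X(N(y)))$. \label{lem_dual}
\end{lemma}

\begin{proof} {\it Step 1: $y$ does not vanish on $X(N(y))$.} We argue by induction on $\ell$, and set $q = 2^{Q_0}$. When $\ell = 1$, send a non-zero polynomial of degree at most $q$ to its set of roots of odd multiplicity in $(0,1)$. This map $\RR P^q \rightarrow X(q)$ is non-trivial on $\pi_1(G_1)$, and so it detects $y = a^q$.

\medskip For $\ell \geq 2$ write $y = \beta^q$, with $\beta = \Sq_1^{Q_1} \cdots \Sq_{\ell-1}^{Q_{\ell-1}} a$. Consider the tower $y' = \Sq_0^{Q_1} \cdots \Sq_{\ell-2}^{Q_{\ell-1}} a$ on $G_{\ell-1}$, and note that $N(y) = q \cdot (1, N(y'))$. By induction, $y'$ evaluates to $1$ on some map $g: P \rightarrow X(N(y'))$, where the polyhedron $P$ is a mod $2$ cycle.

Let $Y$ be $[0,1] \times P$ with both ends collapsed to a single base point, and define $f(t,x) = \{ t \} \times g(x) \in G_{\ell}$. Then $f^* a$ is the suspension of $g^* a$. Steenrod squares commute with suspension, so $\langle f^* \beta, [Y] \rangle = 1$.

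The symmetric power $Y_q$ of $Y$, whose points are unordered $q$-tuples, is again a mod $2$ cycle. Indeed, $\dim Y \geq 2$, so the symmetric group acts freely on $Y^q$ outside a subset of codimension at least two. Summing the values of $f$ gives a map $F: Y_q \rightarrow X(N(y))$.

Divide the range of the first coordinate into $q$ equal intervals. Let $\rho_j: G_{\ell} \rightarrow G_{\ell}$ discard the points outside the $j$-th slab and stretch that slab to the whole cube. Each $\rho_j$ is homotopic to the identity, so
$$ F^* y = \prod_{j=1}^q (\rho_j F)^* \beta. $$
Some $\rho_j F$ vanishes unless each slab contains exactly one point of the $q$-tuple. Hence the map $(\rho_1 F, \ldots, \rho_q F)$ into the smash power $G_{\ell}^{\wedge q}$ factors as $f^{\wedge q} \circ \chi$. Here $\chi: Y_q \rightarrow Y^{\wedge q}$ is a homeomorphism over the complement of the base point. It follows that $\langle F^* y, [Y_q] \rangle = \langle f^* \beta, [Y] \rangle^q = 1$.

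\medskip {\it Step 2: if $y_S$ does not vanish on $X(N)$, then $N_j(S) \leq N_j$ for all $j$.} Take $\pi(x) = (1/2 + x_j/4)_{j \leq \ell}$. Choose distinct interior points $p_y \in B^n$ on the first axis, one for each $y \in S$. Regard $S^i$ as the unit sphere in the first $i+1$ coordinates. For a small $\eta > 0$ and $\theta = (\theta_1, \ldots, \theta_T) \in \Theta(y)$, consider the ball of radius $\eta^{T+1}$ around $p_y + \sum_t \eta^t \theta_t$.

If two elements of a tree differ within their first $Q_0 + \ldots + Q_{j-1}$ coordinates, then their balls have disjoint projections to $\RR^j$. The same is true of balls that belong to different towers. By Proposition \ref{prop_top}, there are trees and a point $\xi \in X(N)$ such that $z_{\pi}(\xi)$ meets all of the corresponding balls. The projection of $\xi$ to $\RR^j$ then has at least $N_j(S)$ points.

\medskip {\it Step 3.} We use induction on the degree of $y$. By Step 1, there is a class $g$ of this degree, coming from $X(N(y))$, with $\langle y, g \rangle = 1$. Suppose that $\langle y_S, g \rangle = 1$ for some $S \neq \{ y \}$. Step 2 and the equality of degrees force $N(S) = N(y)$, and so $S$ has at least two elements. By (\ref{dual}) and the induction hypothesis, $y_S^*$ comes from $X(N(S)) = X(N(y))$. Subtracting all such $y_S^*$ from $g$ leaves $y^*$.
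\end{proof}

It remains to deform the planes so that most of their volume cancels. We need a special case of Mather's theorem on generic projections \cite{Mather}, for which we include a proof.

\begin{lemma} Let $A_0, \ldots, A_j \subseteq \RR^n$ be affine subspaces of dimension less than $j$. For almost every linear map $\pi: \RR^n \rightarrow \RR^j$, there are no distinct points $x_s \in A_s$ with $\pi x_0 = \ldots = \pi x_j$. \label{lem_generic}
\end{lemma}

\begin{proof} The set of exceptional maps is semi-algebraic. If it has positive measure, then on some open set the points $x_s$ and their common image $p$ can be chosen as smooth functions of $\pi$. Fix $\pi$ in this open set, and choose unit vectors $\nu_s \in \RR^j$ orthogonal to $\pi(A_s - A_s)$. Differentiating in an arbitrary direction $\dot{\pi}$ gives $\langle \nu_s, \dot{\pi} x_s \rangle = \langle \nu_s, \dot{p} \rangle$ for all $s$.

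Take a minimal linear dependence $\sum_{s \in J} b_s \nu_s = 0$. Then $\sum_{s \in J} b_s \langle \nu_s, \dot{\pi} x_s \rangle = 0$ for all $\dot{\pi}$. This means that $\sum_{s \in J} b_s L(x_s) \nu_s = 0$ for every linear functional $L$. By minimality, $L(x_s)$ does not depend on $s \in J$. So the points $x_s$ with $s \in J$ coincide. Since $J$ has at least two elements, this is a contradiction.
\end{proof}

The next lemma follows the bend-and-cancel method of Guth \cite{Guth}.

\begin{lemma} For every tower $y$ there is a weak equivalence $z_y: G_{\ell} \rightarrow \cZ$ with $\MM(z_y(\xi)) \leq C v(y)$ for all $\xi \in X(N(y))$. \label{lem_bend}
\end{lemma}

\begin{proof} We may replace the ball by the cube $I = [0,1]^n$, which is bi-Lipschitz equivalent to it. Choose a surjective affine map $\pi$ with $\pi(I) \subseteq (0,1)^{\ell}$, and write $\pi_j$ for its first $j$ components. For a finite set $\Lambda$ of rational numbers, let $\Gamma_j(\Lambda)$ be the set of points that have at least $n-j+1$ coordinates in $\Lambda$. By Lemma \ref{lem_generic}, we may choose $\pi$ so that for all $j$ and $\Lambda$, each fiber of $\pi_j$ contains at most $j$ points of $\Gamma_j(\Lambda)$.

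\medskip Write $N_j = N_j(y)$ and $N_0 = 1$. Define $s_0 = 1$ and $s_j = s_{j-1} 2^{-\lfloor Q_{j-1} / (n-j+1) \rfloor}$. Then, using (\ref{weight}),
\begin{equation} N_{j-1} (s_{j-1} / s_j)^{n-j+1} \leq N_j, \qquad \quad N_{\ell} \, s_{\ell}^k \leq C v(y). \label{scales} \end{equation}
Let $\vphi_j: [0,1] \rightarrow [0,1]$ be the following continuous map. On each interval of the grid of mesh $s_j$, it stretches the concentric subinterval of rational length $\eps_j$ affinely onto the whole interval, and it is constant on the two remaining pieces. Set $\psi_j = \vphi_j \circ \ldots \circ \vphi_1$, and let $\Psi_j: I \rightarrow I$ apply $\psi_j$ to every coordinate. Let $\psi_0$ and $\Psi_0$ be the identity maps.

The domain of $\psi_j$ is divided into {\it ramps}, each mapped affinely onto a grid interval, and {\it plateaus}, each mapped to a grid point. Products of these closed intervals are called boxes. A box is {\it active} if at least $n-j+1$ of its sides are ramps.

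\medskip We choose $\eps_1, \eps_2, \ldots$ in turn so that each fiber of $\pi_j$ meets at most $3^n j$ active boxes of $\Psi_j$. To see that this is possible, let $\eps_j \rightarrow 0$. The ramps shrink to the points of the finite rational set $\Lambda$ consisting of the preimages under $\psi_{j-1}$ of the midpoints of the grid intervals. The active boxes converge to subsets of $\Gamma_j(\Lambda)$, and no point lies in more than $3^n$ of the limiting boxes. If the required bound failed along a sequence, then compactness would give a fiber of $\pi_j$ with more than $j$ points of $\Gamma_j(\Lambda)$.

\medskip Now let $\xi \in X(N(y))$. Let $\Sigma_j \subseteq I$ be the union of the fibers of $\pi_j$ over the projection of $\xi$ to $\RR^j$. There are at most $N_j$ such fibers, and $I = \Sigma_0 \supseteq \Sigma_1 \supseteq \ldots \supseteq \Sigma_{\ell}$. We claim that $\Psi_j(\Sigma_j)$ is covered by $C N_j$ convex sets of dimension at most $n-j$ and diameter at most $\sqrt{n} s_j$.

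This is clear for $j = 0$. Assume it for $j-1$. By (\ref{scales}), the set $\Psi_{j-1}(\Sigma_{j-1})$ meets at most $C N_j$ cubes of the grid of mesh $s_j$. Applying $\vphi_j$ to all coordinates maps each of these cubes to itself. Thus the part of $\Sigma_j$ in inactive boxes is sent by $\Psi_j$ into the $(n-j)$-dimensional faces of these cubes. The part in active boxes consists of at most $3^n j N_j$ convex pieces of dimension at most $n-j$, and each piece is mapped affinely into one grid cube. The claim follows.

\medskip Let $z_y(\xi)$ be the push-forward of $\sum_{p \in \xi} \pi^{-1}(p) \cap I$ under $\Psi_{\ell}$. The map $\Psi_{\ell}$ is homotopic to the identity through Lipschitz maps that preserve $\partial I$, so $z_y$ is a weak equivalence. The mass of a polyhedral mod $2$ chain is at most the $k$-dimensional volume of its support. By the claim and (\ref{scales}), $\MM(z_y(\xi)) \leq C N_{\ell} s_{\ell}^k \leq C' v(y)$.
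\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm_main}] Let $S$ be one of the sets in the expansion of $\alpha$. Consider the map
$$ \prod_{y \in S} X(N(y)) \longrightarrow \cZ, \qquad (\xi_y)_{y \in S} \mapsto \sum_{y \in S} z_y(\xi_y). $$
By Lemma \ref{lem_bend}, all cycles in its image have mass at most $C w(S)$. By Lemma \ref{lem_dual} and (\ref{dual}), its image in homology contains $y_S^*$. Since $\langle \alpha, y_S^* \rangle = 1$, a singular cycle in the product that is mapped to $y_S^*$ provides a family that detects $\alpha$. Hence $V(\alpha) \leq C w(S)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_rank}] The two halves of the proof show that the image of $H_*(\{ \MM \leq W \})$ contains every $y_S^*$ with $w(S) \leq c W$, and lies in the span of those with $w(S) \leq C W$. Let $t(W)$ be the number of towers of weight at most $W$. Counting lattice points in a simplex,
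$$ t(W) = (1 + o(1)) \frac{(\log_2 W)^{\ell}}{\ell!} \prod_{i=0}^{\ell-1} \frac{n-i}{\ell-i} = (1 + o(1)) \binom{n}{k} \frac{(\log_2 W)^{\ell}}{\ell!}. $$
A set $S$ with $w(S) \leq W$ consists of towers of weight at most $W$. Conversely, every set of towers of weight at most $W / t(W)$ satisfies $w(S) \leq W$. So the number of sets with $w(S) \leq W$ lies between $2^{t(W / t(W))}$ and $2^{t(W)}$, and the corollary follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHK} Akopyan, A., Hubard, A., Karasev, R., {\it Lower and upper bounds for the waists of different spaces.} Topol. Methods Nonlinear Anal. 53 (2019), 457--490.

\bibitem{Alm} Almgren, F. J., {\it The homotopy groups of the integral cycle groups.} Topology 1 (1962), 257--299.

\bibitem{BL} Brascamp, H. J., Lieb, E. H., {\it On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems.} J. Funct. Anal. 22 (1976), 366--389.

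\bibitem{Cartan} Cartan, H., {\it Alg\`ebres d'Eilenberg--MacLane et homotopie.} S\'eminaire Henri Cartan 7 (1954/55).

\bibitem{Eldan} Eldan, R., {\it Thin shell implies spectral gap up to polylog via a stochastic localization scheme.} Geom. Funct. Anal. 23 (2013), 532--569.

\bibitem{Gr88} Gromov, M., {\it Dimension, non-linear spectra and width.} Lecture Notes in Math. 1317, Springer (1988), 132--184.

\bibitem{Gr03} Gromov, M., {\it Isoperimetry of waists and concentration of maps.} Geom. Funct. Anal. 13 (2003), 178--215.

\bibitem{Gr20} Gromov, M., {\it Morse spectra, homology measures, spaces of cycles and parametric packing problems.} In: What's Next? The Mathematical Legacy of William P. Thurston, Princeton Univ. Press (2020).

\bibitem{Guth} Guth, L., {\it Minimax problems related to cup powers and Steenrod squares.} Geom. Funct. Anal. 18 (2009), 1917--1987.

\bibitem{GL} Guth, L., Liokumovich, Y., {\it Parametric inequalities and Weyl law for the volume spectrum.} arXiv:2202.11805.

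\bibitem{Hat} Hatcher, A., {\it Algebraic topology.} Cambridge Univ. Press (2002).

\bibitem{K} Klartag, B., {\it Convex geometry and waist inequalities.} Geom. Funct. Anal. 27 (2017), 130--164.

\bibitem{LMN} Liokumovich, Y., Marques, F. C., Neves, A., {\it Weyl law for the volume spectrum.} Ann. of Math. 187 (2018), 933--961.

\bibitem{LV} Lov\'asz, L., Vempala, S., {\it The geometry of logconcave functions and sampling algorithms.} Random Structures Algorithms 30 (2007), 307--358.

\bibitem{Mather} Mather, J. N., {\it Generic projections.} Ann. of Math. 98 (1973), 226--245.

\bibitem{McC} McCord, M. C., {\it Classifying spaces and infinite symmetric products.} Trans. Amer. Math. Soc. 146 (1969), 273--298.

\bibitem{Serre} Serre, J.-P., {\it Cohomologie modulo $2$ des complexes d'Eilenberg--MacLane.} Comment. Math. Helv. 27 (1953), 198--232.

\bibitem{Staffa} Staffa, B., {\it Weyl law for $1$-cycles.} Preprint (2024).

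\bibitem{Weyl} {\it Weyl law for the $p$-width of $k$-cycles.} Preprint (2026), arXiv:2612.08553.

\end{thebibliography}

\end{document}
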